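# Orbital stability of multi-solitons of the Gross–Pitaevskii equation in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider superpositions of travelling waves, such as vortex rings, for the Gross–Pitaevskii equation in $\mathbf R^3$. Each wave is assumed to minimize the energy locally at fixed momentum. Our first result is that any finite number of such waves, with distinct velocities and placed far apart on trajectories that do not collide, is orbitally stable in the energy space for all positive times. No symmetry, decay, nondegeneracy or lower bound on the relative speeds is required. Our second result is an integrated decay estimate for the energy between the waves. Both rest on an almost monotonicity formula for the momentum. To prove it we show that the negative part of the stress, which lives on a thin set, disappears under averaging.

## 1. Introduction

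The Gross–Pitaevskii equation
$$i\partial_t\psi+\Delta\psi+(1-|\psi|^2)\psi=0,\qquad x\in\mathbf R^3,\tag{1.1}$$
describes a superfluid at rest at infinity, with speed of sound $\sqrt2$. Its subsonic travelling waves, which are vortex rings at low speed, were computed by Jones and Roberts [JR] and constructed in [BOS, BGSa, Ma]. Chiron and Mariş [CM] proved that the set of minimizers of the energy at fixed momentum is orbitally stable; see [LWZ] for a spectral approach. These results concern a single wave.

In this paper we treat several waves. Proposition 4.1 states that a solution which starts near a widely spaced superposition of $N$ minimizing waves stays near such superpositions forever, provided the velocities are distinct and the trajectories do not meet. It applies to local minimizers, and in particular to the global minimizers of [CM] at all but countably many values of the modulus of the momentum. Proposition 6.1 adds that, in a time-averaged sense, no energy remains between the waves.

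The closest earlier result is the stability of chains of dark solitons on the line, due to Béthuel, Gravejat and Smets [BGSm] and extended to general nonlinearities by Berthoumieu [Be]. It follows the scheme of Martel, Merle and Tsai [MMT1, MMT2], which combines the stability of each soliton with the almost monotonicity of localized conserved quantities. We know of no such result for (1.1) in three dimensions.

On the line, the flux of momentum between two solitons is a positive definite quadratic form, which absorbs the nonlinear terms. In $\mathbf R^3$ this fails for two reasons. The flux contains the Lagrangian of the sound waves, which has no sign. Moreover, the remaining part vanishes on waves running along the separating surface, so it cannot absorb the cubic terms. Bounding these terms by the energy gives an error that grows like $\log t$.

We use a multiplier which is almost conformal inside a subsonic cone and is the Morawetz multiplier [Mo] outside it. The Lagrangian is removed by equipartition, the longest waves being treated as sound generated by a quadratic source, as in Lighthill's analogy [Li]. Outside the cone, the cubic terms matter only on a thin set, and we show that a conserved symmetric tensor cannot sustain a negative transverse stress on such a set.

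This last fact is a quantitative relative of the rank bounds in [ADHR], and is related to the estimates for divergence-measure fields in [Se, DP]. Its proof uses a multiplier adapted to the concentrations of the solution, in the spirit of Graf's vector field in $N$-body scattering [Gr]. The last step is the argument of Cazenave and Lions [CL], applied to sequences that escape to infinity. Caliaro and Noja [CN] use it in this form, together with continuity in time, to confine a soliton to one edge of a graph.

Section 2 collects the background and defines the admissible waves. Section 3 contains the result on symmetric tensors. In Section 4 we state the stability result and deduce it from the monotonicity formula, which is proved in Section 5. Section 6 gives the decay estimate and some open problems.

## 2. Preliminaries

### 2.1. The equation in the energy space

We write
$$\eta=\eta_\psi=|\psi|^2-1,\qquad j=\operatorname{Im}(\bar\psi\nabla\psi),\qquad e=|\nabla\psi|^2+\tfrac12\eta^2,\qquad E(\psi)=\int e .$$
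Up to a constant phase, every function of finite energy belongs to
$$\mathcal E=\{\psi:\ \psi-1\in L^6,\ \nabla\psi\in L^2,\ \eta\in L^2\}.$$
We give $\mathcal E$ the distance $\|\nabla\psi-\nabla\phi\|_2+\|\eta_\psi-\eta_\phi\|_2$.

By Gérard's theorem [Ge], each $\psi_0\in\mathcal E$ generates a unique solution $\psi\in C(\mathbf R,\mathcal E)$, and $E$ is conserved. The equation gives $\partial_t\psi\in L^\infty H^{-1}$. Since $\eta\psi\in L^2_{loc}$, mollification in $x$ justifies the conservation laws
$$\partial_t\eta+2\operatorname{div}j=0,\qquad \partial_tj+\operatorname{div}\big(2\operatorname{Re}\nabla\bar\psi\otimes\nabla\psi+\tfrac12\eta^2I\big)+\nabla\big(\eta-\tfrac12\Delta\eta\big)=0.\tag{2.1}$$

For $\psi\in\mathcal E$ one can write $j=p'+\nabla\theta'$ with $p'\in L^1$ and $\nabla\theta'\in L^2$. The momentum $P(\psi)=\int p'$ does not depend on the decomposition and is continuous on $\mathcal E$. See [CM, Section 2 and Corollary 4.13], where the opposite sign is used.

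### 2.2. Minimizing families of travelling waves

A travelling wave of velocity $c\in\mathbf R^3$ is a function $U\in\mathcal E$ such that $U(x-ct)$ solves (1.1). It is a smooth critical point of $E-c\cdot P$ and tends to $1$ at infinity (see [BGSa]).

**Definition 2.1.** Let $|c|<\sqrt2$ and $q\neq0$. A nonempty compact set $\mathcal G\subset\mathcal E$ is a *minimizing family* of velocity $c$, momentum $q$ and energy $E_0$ if:

1. every $U\in\mathcal G$ is a travelling wave of velocity $c$, with $P(U)=q$ and $E(U)=E_0$;
2. every $V$ in some neighbourhood of $\mathcal G$ with $P(V)=q$ satisfies $E(V)\ge E_0$, with equality only for translates of elements of $\mathcal G$.

Let $E_{\min}(s)=\inf\{E(\psi):P_1(\psi)=s\}$. We recall the following from [CM, Theorem 1.1].

- The function $E_{\min}$ is concave and increasing, and there is $q_0>0$ with $E_{\min}(s)<\sqrt2s$ for $s>q_0$.
- For $s>q_0$, minimizers exist and minimizing sequences are precompact up to translations.
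- Each minimizer is a travelling wave moving in the direction of its momentum, with speed between the one-sided derivatives of $E_{\min}$ at $s$.

The distance in [CM] involves $|\psi|$ instead of $\eta$. By Sobolev's inequality it has the same convergent sequences in $\mathcal E$.

**Lemma 2.2.** *Let $|q|>q_0$ be a point of differentiability of $E_{\min}$. Then the minimizers of $E$ at momentum $q$ are the translates of a minimizing family of velocity $E_{\min}'(|q|)q/|q|$.*

*Proof.* Concavity gives $E_{\min}'(|q|)<\sqrt2$. Let $\mathcal G$ consist of the minimizers $U$ for which $x\mapsto\int_{B(x,1)}\eta_U^2$ is maximal at $0$. Any sequence in $\mathcal G$ has a subsequence that converges after translations. The limit has $\eta\ne0$, because a function of modulus one has zero momentum. The normalization then forces the translations to be bounded, so $\mathcal G$ is compact. ∎

**Lemma 2.3.** *Let $\mathcal G$ be a minimizing family and $\mu>0$. For $V$ close enough to $\mathcal G$,*
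$$E(V)\ge E_0+c\cdot(P(V)-q)-\tfrac\mu2|P(V)-q|.$$

*Proof.* For a matrix $M$ near $I$ put $V_M=V(M^{-1}\cdot)$, so that $P(V_M)=(\det M)M^{-T}P(V)$. The function $f_V(M)=E(V_M)-c\cdot P(V_M)$ is smooth in $M$. Its coefficients $\int\operatorname{Re}\partial_i\bar V\partial_lV$, $\int\eta_V^2$ and $P(V)$ are continuous in $V$.

For $U\in\mathcal G$ we have $Df_U(I)=0$. To see this, take inner variations along a linear vector field cut off at radius $R$, and let $R\to\infty$ using $e,p'\in L^1$.

Since $q\ne0$, there is $M$ with $P(V_M)=q$ and $|M-I|\le C|P(V)-q|$. As $V$ approaches $\mathcal G$, so does $V_M$, and
$$E_0-c\cdot q\le f_V(M)\le f_V(I)+o(1)|P(V)-q|.\qquad∎$$

## 3. Symmetric tensors that are positive outside a thin set

For a symmetric $3\times3$ matrix $S$ let
$$\mathcal N(S)=\max_{|\hat x|=1}\,(\operatorname{tr}S-S\hat x\cdot\hat x)_- .$$
Let $h\ge4$. A set $\mathcal B\subset\mathbf R^{1+3}$ is *$h$-thin* if, for each time interval of length one, the union of the corresponding time slices of $\mathcal B$ is covered by at most $h$ balls of radius $h$. We fix $\varepsilon_0=7^{-3}/4$.

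**Proposition 3.1.** *Let $\Omega\subset\mathbf R^{1+3}$ be open. Let $p,S,f\in L^1(\Omega)$ be continuous with continuous spatial derivatives, with $S$ symmetric and $\partial_tp+\operatorname{div}S=f$. Suppose that there are integrable functions $\nu,r\ge0$ and an $h$-thin set $\mathcal B$ such that*
$$S\ge-\nu I\ \text{ and }\ \nu\le\varepsilon_0\operatorname{tr}S+r\ \text{ in }\Omega,\qquad \nu\le r\ \text{ in }\Omega\setminus\mathcal B.\tag{3.1}$$
*For $m\ge1$ put $h_m=h^{7^m}$. There is a smooth probability density $\varphi$ on $\mathbf R^{1+3}$, supported in the ball of radius $h_m$, such that*
$$\int_{\operatorname{dist}(\cdot,\Omega^c)>h_m}\mathcal N(\varphi*S)\le C(7^{-3m}+h^{-1})(\|p\|_1+\|S\|_1)+C\|r\|_1+Ch_m\|f\|_1,$$
*where $C$ is an absolute constant.*

We first prove a planar statement.

**Lemma 3.2.** *Let $\alpha,\beta,\gamma\in C^1_c(\mathbf R^2)$ be functions of $(x,s)$. Suppose that $f_1=\partial_x\alpha+\partial_s\beta$ and $f_2=\partial_x\beta+\partial_s\gamma$ have $L^1$ norms at most $F>0$. For each $H>0$ there is a function $0\le w\le1$ such that*
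$$\iint\alpha\ge\iint w\alpha-\frac{F^2}H,\qquad \iint w(\gamma-H)_+\le\iint\gamma_-.$$

*Proof.* Set
$$\tilde\gamma=\gamma+\int_{-\infty}^s(f_2)_-\,ds'+\int_s^\infty(f_2)_+\,ds'+\gamma_0(x),$$
where $\gamma_0\in C_c(\mathbf R)$ is nonnegative with integral $F-\|(f_2)_+\|_1$. Then $\tilde\gamma\ge\gamma$, $\partial_s\tilde\gamma=-\partial_x\beta$, and $\int\tilde\gamma\,dx=F$ for all $s$.

Choose an interval $(x_0,x_1)$, longer than $F/H$, that contains all the supports in $x$. Put $G=H^{-1}\int_{x_0}^x\tilde\gamma$, so that $\partial_sG=-\beta/H$. Let $g(\cdot,s)$ be the projection of $G(\cdot,s)$, in $L^2(x_0,x_1)$, onto the closed convex set
$$\{g:\ 0\le g'\le1,\ g(x_0)=0,\ g(x_1)=F/H\}.$$
We take $w=1-\partial_xg$ on the interval and $w=1$ outside it.

The projection is $1$-Lipschitz and monotone. Hence $\partial_sg\in L^\infty_sL^2_x$ and $\int\partial_sg\,\partial_sG\,dx\ge0$ for almost every $s$. The first inequality follows:
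$$\iint\alpha\,\partial_xg=-\iint gf_1-\iint\beta\,\partial_sg\ge-F^2/H.$$

Now fix $s$ and let $\Psi$ be a primitive of $G-g$. The variational inequality for the projection says that $g'$ minimizes $\int\Psi g'$ among functions with values in $[0,1]$ and integral $F/H$. After adding a constant to $\Psi$, we therefore have $w=0$ on $\{\Psi<0\}$ and $w=1$ on $\{\Psi>0\}$.

Almost everywhere on $\{\Psi=0\}$ we have $\Psi''=0$, so $\tilde\gamma=Hg'\le H$. On a component $(a,b)$ of $\{\Psi>0\}$,
$$\int_a^b\tilde\gamma=H(\Psi'(b)-\Psi'(a))\le0.$$
This includes components ending at $x_0$ or $x_1$, where $\Psi'=0$. Thus
$$\int w(\gamma-H)_+\le\int_{\Psi>0}\tilde\gamma_+\le\int\tilde\gamma_-\le\int\gamma_-.\qquad∎$$

*Proof of Proposition 3.1.* Let $\varphi_0$ be a standard mollifier of radius $h^5$ on $\mathbf R^{1+3}$. At points whose distance from $\Omega^c$ exceeds $h^5$, we claim that
$$\mathcal N(\varphi_0*S)\le4\varepsilon_0\,\varphi_0*\mathcal N(S)+4\varphi_0*r+Ch^4\big(|\nabla_{t,x}\varphi_0|*(|p|+|S|)+\varphi_0*|f|\big).\tag{3.2}$$

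Translate the point to the origin and rotate the direction in $\mathcal N$ to the third axis. Let $\sigma,\bar\nu,\bar r$ be the integrals in $t$ of $\varphi_0S,\varphi_0\nu,\varphi_0r$. Then
$$\operatorname{div}\sigma=\int(\varphi_0f+p\,\partial_t\varphi_0+S\nabla\varphi_0)\,dt.$$
Take any $F>\|\operatorname{div}\sigma\|_1$ and write $\sigma_\perp=\sigma_{11}+\sigma_{22}$. Where $\sigma_{33}<0$ we have $\operatorname{tr}\sigma\le\sigma_\perp$, so (3.1) gives
$$(\sigma_{33})_-\le\varepsilon_0(\sigma_\perp)_++\bar r.$$

Moreover $\bar\nu\le\bar r$ outside $Ch^6$ balls of radius $h$. Their projection $D$ on the $(x_1,x_3)$ plane has area at most $Ch^8$, and
$$\bar\nu\le\varepsilon_0\mathbf 1_D(x_1,x_3)(\sigma_\perp+\sigma_{33})+\bar r.$$

Apply Lemma 3.2 to the integrals in $x_2$ of $\sigma_{11},\sigma_{13},\sigma_{33}$. This is where the symmetry of $S$ is used. We obtain
$$-\int\sigma_{11}\le\frac{F^2}H+\int w\bar\nu\le\frac{F^2}H+H|D|+2\varepsilon_0\int(\sigma_\perp)_++2\int\bar r.$$
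Choose $H=Fh^{-4}$ and add the same estimate for $\sigma_{22}$:
$$-\int\sigma_\perp\le Ch^4F+4\varepsilon_0\int(\sigma_\perp)_++4\int\bar r.$$
If the left side is positive, then $\int(\sigma_\perp)_+\le\int(\sigma_\perp)_-\le\iint\varphi_0\mathcal N(S)$. This proves (3.2).

The equation and (3.1) are preserved by convolution with $\varphi_0$, once $\mathcal B$ is replaced by its $h^5$-neighbourhood, which is $h^7$-thin. We can therefore iterate, with $h_i=h^{7^i}$ at step $i$. Let $N_i$ be the integral of $\mathcal N$ over the remaining domain after $i$ steps. Then
$$N_{i+1}\le7^{-3}N_i+4\|r\|_1+Ch_i^{-1}(\|p\|_1+\|S\|_1)+Ch_i^4\|f\|_1.$$
Since $\sum_{i<m}h_i^5\le h_m$, the result follows. ∎

## 4. Orbital stability of multi-solitons

### 4.1. Statement of the result

Let $\mathcal G_1,\dots,\mathcal G_N$ be minimizing families with velocities $c_k$, momenta $q_k$ and energies $E_k$. For $\mathbf x=(x_1,\dots,x_N)$ define
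$$\mathfrak d(\psi;\mathbf x)=\min_{U_k\in\mathcal G_k}\Big(\Big\|\nabla\psi-\sum_k\nabla U_k(\cdot-x_k)\Big\|_2+\Big\|\eta_\psi-\sum_k\eta_{U_k}(\cdot-x_k)\Big\|_2\Big).$$

**Proposition 4.1.** *Assume that the $c_k$ are pairwise distinct. Let $Y_1,\dots,Y_N\in\mathbf R^3$ satisfy $Y_k+sc_k\ne Y_l+sc_l$ for all $s\ge0$ and $k\ne l$. For every $\varepsilon>0$ there are $\delta_0,L_0>0$ with the following property. Let $L\ge L_0$, and let $\psi_0\in\mathcal E$ satisfy*
$$\mathfrak d(\psi_0;\mathbf x^0)\le\delta_0\quad\text{for some }\mathbf x^0\text{ with }|x^0_k-LY_k|\le\delta_0L.$$
*Then for every $t\ge0$ there is $\mathbf x(t)$ such that the solution of (1.1) satisfies*
$$\mathfrak d(\psi(t);\mathbf x(t))<\varepsilon,\qquad|x_k(t)-LY_k-c_kt|\le\varepsilon(L+t).$$

*Remark.* By dominated convergence, $\mathfrak d(\prod_kU_k(\cdot-x_k);\mathbf x)\to0$ as the mutual distances of the $x_k$ tend to infinity. So the proposition covers all small finite-energy perturbations of these products. The choice $Y_k=c_k$ is always allowed. It gives the stability of $\prod_kU_k(x-x_k-c_kt)$ from a large time on, for arbitrary $x_k$.

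### 4.2. Solutions close to a multi-soliton

Put $\gamma_k(t)=LY_k+c_kt$. Fix numbers $c_\pm$ with
$$\max(|c_1|,\dots,|c_N|,\sqrt2-\varepsilon)<c_-<c_+<\sqrt2.$$
Fix $r_0>0$, independent of $L$, such that
$$|c_k|+4r_0\le c_-,\qquad|\gamma_k(t)-\gamma_l(t)|\ge8r_0(L+t)\quad(k\ne l,\ t\ge0).$$
Let $\chi$ be a smooth cutoff equal to $1$ on $B(0,r_0)$ and supported in $B(0,2r_0)$. Fix $\lambda\in(0,1)$ with
$$\kappa_0:=c_+(\lambda+1/\sqrt2)<1.$$

We shall then choose, in this order, a small $\mu\le\min(\varepsilon,r_0/4)$, a small $\delta_1$, a large $\rho$, a small $\delta<\varepsilon$, and a large $L$. Constants written $C$ or $O(\cdot)$ are independent of these five parameters. Constants implied by $\lesssim$ may depend on $\mu,\delta_1,\rho$, but not on $\delta$, $L$, the time or the solution.

The function
$$D(t)=\min\{\mathfrak d(\psi(t);\mathbf x):\ |x_k-\gamma_k(t)|\le\mu(L+t)\text{ for all }k\}$$
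is continuous. We call *centres* at time $t$ any $\mathbf x$ obeying these constraints with $\mathfrak d(\psi(t);\mathbf x)\le\delta$. In this subsection and in Section 5 we assume:
$$D\le\delta\text{ on }[0,t^*],\text{ and there are centres at }t=0\text{ with }|x_k-\gamma_k(0)|\le\mu L/4.\tag{4.1}$$

Let $f^\flat=\Gamma*f$, where $\Gamma$ is the probability density on $B(0,\lambda)$ proportional to $\exp(-1/(1-|x/\lambda|^2))$. We write
$$n=\eta^\flat,\qquad K=(|\nabla\psi|^2)^\flat,\qquad\operatorname{Cov}(f,g)=(fg)^\flat-f^\flat g^\flat,\qquad\operatorname{Var}f=\operatorname{Cov}(\bar f,f).$$
Since $-D^2\log\Gamma\ge2\lambda^{-2}I$, the Brascamp–Lieb inequality [BL] gives $\operatorname{Var}\psi\le\lambda^2K$.

**Lemma 4.2.** *Given $\mu$ and $\delta_1$, there is $\rho$ such that the following holds for small $\delta$ and large $L$. There are smooth curves $z_k$ on $[0,t^*]$ with*
$$|\dot z_k-c_k|\le\mu/2,\qquad|z_k-\gamma_k|\le\mu(L+t)/2,$$
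*and $|x_k-z_k(t)|\le C$ for all centres at time $t$. On the complement of $\bigcup_kB(z_k,\rho-3)$, both $\int e$ and $\|\psi-1\|_6^2$ are at most $\delta_1^2$.*

*Proof.* For $U\in\mathcal G_k$ we have $\eta_U^\flat\ne0$, because $\eta_U\ne0$ and $\widehat\Gamma$ is analytic. By compactness there are $a,C_1>0$ such that, for all these $U$, $\|\eta_U^\flat\|_\infty\ge4a$ and $|\eta_U^\flat|\le a$ outside $B(0,C_1)$.

Let $\mathbf x(t)$ be centres, with profiles $U_k$. Let $\delta\to0$ and $L\to\infty$. Uniformly in $|x-\gamma_k(t)|\le r_0(L+t)$, the difference $\psi-U_k(\cdot-x_k)$ is $o(1)$ in $H^1(B(x,1))$. By (2.1), in this region
$$n=\eta_{U_k}^\flat(\cdot-x_k)+o(1),\qquad\partial_tn+c_k\cdot\nabla n=o(1).$$

Put $\tau=4C_1/\mu$. Start from a point near $x_k(t)$ where $|n|\ge3a$, and follow it with velocity $c_k$. For a time $\tau$ we keep $|n|\ge2a$. Hence, for any choice of centres,
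$$|x_k(t')-x_k(t)-c_k(t'-t)|\le2C_1\qquad\text{if }|t'-t|\le\tau.$$

Define $z_k-c_kt$ by interpolating $x_k-c_kt$ linearly between multiples of $\tau$, keeping it constant after the last one, and smoothing. The bounds on $z_k$ follow from this and (4.1). The last assertion follows from Sobolev's inequality and the compactness of the $\mathcal G_k$. ∎

We call $\mathcal C(t)=\bigcup_k\overline{B}(z_k(t),\rho+1)$ the *cores*. Let $\zeta$ be a smooth function of the distances $|x-z_k|-\rho$, equal to $0$ on the balls $B(z_k,\rho)$ and to $1$ outside $\mathcal C$. If $\delta_1$ is small, then $|\psi^\flat-1|\le1/2$ on the support of $\zeta$. We can therefore set
$$\theta=\zeta\operatorname{Arg}\psi^\flat,\qquad p=j^\flat-\nabla\theta,\qquad\pi=\partial_t\theta+n-\tfrac12\Delta n,$$
$$S=\big(2\operatorname{Re}\nabla\bar\psi\otimes\nabla\psi+\tfrac12\eta^2I\big)^\flat+\pi I.$$
By (2.1) these fields satisfy, on all of $\mathbf R^3$,
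$$\partial_tn+2\Delta\theta=-2\operatorname{div}p,\qquad\partial_t\theta+n-\tfrac12\Delta n=\pi,\tag{4.2}$$
$$\partial_tp+\operatorname{div}S=0.\tag{4.3}$$

To describe $S$, let $Q\ge0$ be the matrix $\operatorname{Re}\operatorname{Cov}(\partial_i\bar\psi,\partial_l\psi)$, and put
$$S_+=2\nabla\theta\otimes\nabla\theta+\tfrac12\nabla n\otimes\nabla n,\qquad\mathcal L=|\nabla\theta|^2-\tfrac12n^2-\tfrac14|\nabla n|^2,$$
$$\bar e=\operatorname{tr}Q+|\nabla\theta|^2+\tfrac14|\nabla n|^2+\tfrac12n^2,\qquad Z=\zeta\nabla\big(\log|\psi^\flat|-\tfrac12n\big).$$
Cubic errors will be measured by $\mathfrak c$, where
$$\omega(x)=\|\eta\|_{L^2(B(x,3))}+\inf_{b\in\mathbf C}\|\psi-b\|_{L^2(B(x,3))},\qquad\mathfrak c=\mathbf 1_{B(0,2)}*\big(\omega K\mathbf 1_{\mathcal C^c}+\mathbf 1_{\mathcal C}\big).$$
With $e^\sharp(x)=\int_{B(x,3)}e$ we have $\omega^2\le Ce^\sharp$. In particular $\omega\le C\delta_1$ outside $\mathcal C$.

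**Lemma 4.3.** *For every $m$, $\|(n,\nabla\theta)\|_{H^m}+\|(p,\pi,S,Z)\|_{W^{m,1}}\lesssim1$. Outside $\mathcal C$ we have $|p|+|S|+\bar e\le Ce^\sharp$ and $K\le C\operatorname{tr}(S_++Q)$. Everywhere,*
$$S=S_++2Q+(\operatorname{div}Z-\mathcal L)I+O(\mathfrak c),\tag{4.4}$$
$$\mathcal T:=\nabla\theta\cdot p+\tfrac12n\pi=\tfrac12\operatorname{div}(nZ)+O(\mathfrak c),\tag{4.5}$$
$$|p|\le(\lambda+1/\sqrt2)\,\bar e+C\mathfrak c,\qquad\bar e\le e^\flat+C\mathfrak c.\tag{4.6}$$

*Proof.* In $\mathcal C$ all the fields and their spatial derivatives are bounded, and $\mathfrak c\ge1/C$. So fix $x\notin\mathcal C$ and write $u=\psi^\flat=ae^{i\theta}$. Let $k=\int_{B(x,1)}|\nabla\psi|^2$, and define $\omega_1$ as $\omega$ but with radius $1$. Then $\omega_1k\le\int_{B(x,2)}\omega K\le C\mathfrak c(x)$.

From the definitions and from $\partial_tu=i\Delta u-i(\eta\psi)^\flat$ we get the exact formulas
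$$a^2=1+n-\operatorname{Var}\psi,\qquad p=(a^2-1)\nabla\theta+\operatorname{Im}\operatorname{Cov}(\bar\psi,\nabla\psi),$$
$$\pi=\operatorname{div}Z+|\nabla\log a|^2-|\nabla\theta|^2-\operatorname{Re}\big(\operatorname{Cov}(\eta,\psi)/u\big).$$
Any derivative of a covariance at $x$ is bounded by a constant times the product of the $L^2(B(x,1))$ oscillations of its arguments. Thus $p,\pi,S,Z$ and their derivatives are $O(e^\sharp)$, while $n,\nabla\theta$ and their derivatives are $O(\sqrt{e^\sharp})$. This gives the norm bounds.

With $u$ frozen at $x$, we have
$$\eta=a^2-1+2\operatorname{Re}\big(\bar u(\psi-u)\big)+|\psi-u|^2.\tag{4.7}$$
By the Sobolev–Poincaré inequality, $\|\psi-u\|^2_{L^4(B(x,1))}\le Ck$. So the oscillation of $\eta$ is $O(\sqrt k)$, and
$$n,\ a^2-1=O(\omega_1),\qquad\nabla n,\ \nabla\theta=O(\sqrt k),\qquad\operatorname{Var}\psi,\ p,\ Z,\ \nabla a-\tfrac12\nabla n=O(\omega_1\sqrt k).$$

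Taking the covariance of (4.7) with $\eta$ gives $2\operatorname{Re}(\bar u\operatorname{Cov}(\eta,\psi))=\operatorname{Var}\eta+O(\omega_1k)$. Hence
$$\pi=\operatorname{div}Z+\tfrac14|\nabla n|^2-|\nabla\theta|^2-\tfrac12\operatorname{Var}\eta+O(\mathfrak c),$$
which implies (4.5). Next,
$$2(\operatorname{Re}\nabla\bar\psi\otimes\nabla\psi)^\flat=2Q+2a^2\nabla\theta\otimes\nabla\theta+2\nabla a\otimes\nabla a=2Q+S_++O(\mathfrak c).$$
Together with $(\eta^2)^\flat=n^2+\operatorname{Var}\eta$, this gives (4.4) and $\bar e=K+\frac12n^2+O(\mathfrak c)$. Since $|p|\le|n||\nabla\theta|+\lambda K+C\mathfrak c$, we get (4.6).

Finally, $|\nabla\operatorname{Var}\psi|^2\le4\operatorname{Var}\psi\operatorname{tr}Q$. Thus $|\nabla a|^2\le C(|\nabla n|^2+\operatorname{tr}Q)$, which gives the bound on $K$. ∎

Choose $\delta_1$ so small that (4.6) gives, for some $\kappa<1$ and all $\varrho>\rho+3$,
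$$c_+\int_{(\bigcup B(z_k,\varrho))^c}|p|\le\kappa\int_{(\bigcup B(z_k,\varrho-3))^c}e.\tag{4.8}$$

### 4.3. Proof of orbital stability

Take $\delta$ so small that Definition 2.1(2) and Lemma 2.3 apply within distance $\delta$ of each $\mathcal G_k$. Suppose that Proposition 4.1 fails. Then there are $L_m\to\infty$, solutions $\psi_m$ with $D_m(0)\to0$, and times $t_m$ such that (4.1) holds with $t^*=t_m$ and
$$D_m(t_m)=\delta.$$
In particular $E(\psi_m)\to\sum_kE_k$. We omit the index $m$ on $p$ and $z_k$, and first isolate the variational step.

**Lemma 4.4.** *Let $0\le T_m\le T_m'\le t_m$ with $D_m(T_m)\to0$, and let $\beta\ge0$. Suppose that for every choice of vectors $v_k$ with $|v_k-c_k|\le\mu$ there are vector fields $X_m$ such that:*

1. *$|X_m|\le c_+$;*
2. *$X_m(t,z_k(t)+\cdot)\to v_k$ locally uniformly, for $t=T_m$ and for $t=T_m'$;*
3. *$\liminf\big[\int X_m\cdot p\big]_{T_m}^{T_m'}\ge-\beta$.*

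*Then, for any $\varrho_m\to\infty$, the energy of $\psi_m(T_m')$ outside $\bigcup_kB(z_k,\varrho_m)$ has upper limit at most $\beta/(1-\kappa)$. If $\beta=0$, then $D_m(T_m')\to0$.*

*Proof.* We may pass to subsequences. Let $\mathbf x^m$ be centres at time $T_m'$. The functions $\psi_m(T_m',\cdot+x_k^m)$ converge weakly in $H^1_{loc}$ to some $V_k\in\mathcal E$ within distance $\delta$ of $\mathcal G_k$. Put
$$G=\sum_k(E_k-E(V_k)),\qquad d_k=P(V_k)-q_k.$$
By lower semicontinuity $G\ge0$, and the upper limit of the energy outside $\bigcup B(z_k,\varrho)$ is at most $G+o(1)$ as $\varrho\to\infty$.

By Lemma 4.3, $p(T_m',\cdot+x_k^m)$ converges locally uniformly to an integrable field $j_{V_k}^\flat-\nabla\theta_k$ with $\nabla\theta_k\in L^2$. Its integral is $P(V_k)$. Indeed, it differs from $(p')^\flat$, with $p'$ as in Section 2.1, by a gradient in $L^1\cap L^2$, and such a gradient has integral zero. By (4.8),
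$$\limsup\Big|\int X_m\cdot p\,(T_m')-\sum_kv_k\cdot P(V_k)\Big|\le\kappa G.$$

At time $T_m$ the profiles can be taken in $\mathcal G_k$, and the same argument gives $\int X_m\cdot p\,(T_m)\to\sum v_k\cdot q_k$. Hence
$$\sum_kv_k\cdot d_k+\kappa G\ge-\beta.$$
On the other hand, Lemma 2.3 gives $-G\ge\sum c_k\cdot d_k-\frac\mu2\sum|d_k|$. Choose $v_k=c_k-\mu d_k/|d_k|$, with $v_k=c_k$ if $d_k=0$. Adding the two inequalities yields
$$(1-\kappa)G+\tfrac\mu2\sum_k|d_k|\le\beta.$$
This proves the first assertion.

If $\beta=0$, then $G=0$ and all $d_k$ vanish. By Definition 2.1, each $V_k$ is then a translate of an element of $\mathcal G_k$. Expanding the squares gives
$$\Big\|\nabla\psi_m-\sum_k\nabla V_k(\cdot-x^m_k)\Big\|_2^2+\tfrac12\Big\|\eta_{\psi_m}-\sum_k\eta_{V_k}(\cdot-x_k^m)\Big\|_2^2\to G=0.$$
The corresponding translation points stay at bounded distance from $z_k$. Since $|z_k-\gamma_k|\le\mu(L_m+t)/2$, they obey the constraints in the definition of $D_m$. ∎

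*Proof of Proposition 4.1.* We first treat times of order $L_m$. Let $T_m\le t_m$ satisfy $D_m(T_m)\to0$, and put $T_m'=\min(T_m+\sigma L_m,t_m)$, where $\sigma>0$ is to be chosen. Let $G^*$ be the upper limit, as $m\to\infty$, of the supremum over $[T_m,T_m']$ of the energy outside $\bigcup B(z_k,r_0L_m/2)$.

Take
$$X_m=\sum_kv_k\,\chi\Big(\frac{x-\gamma_k(t)}{L_m+t}\Big).$$
Its derivatives are $O(1/L_m)$ and vanish within distance $7r_0L_m/8$ of the $z_k$. By (4.3) and Lemma 4.3, $\int X_m\cdot p$ varies by at most $C\sigma G^*+o(1)$ on $[T_m,T_m']$.

Apply Lemma 4.4 at times where the supremum is nearly attained. It gives $G^*\le C\sigma G^*/(1-\kappa)$. For a fixed small $\sigma$ this forces $G^*=0$, and a second application gives $D_m(T_m')\to0$. In particular $T_m'<t_m$ for large $m$.

Starting from $0$ and repeating this finitely many times, we reach times $T_m$ with
$$\Theta L_m\le T_m<t_m,\qquad D_m(T_m)\to0,\qquad\text{where }\Theta=1+2\max_k|Y_k|/\mu.$$
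At time $T_m$, the $L^2$ norm of $(n,\nabla\theta)$ outside the balls $B(z_k,T_m^{1/4})$ tends to zero, by Lemma 4.3. Its $L^1$ norm inside these balls is $\lesssim T_m^{3/8}$. Therefore
$$\|e^{T_m\Delta}(n,\nabla\theta)(T_m)\|_2\to0.$$

Proposition 5.1 below now supplies the hypotheses of Lemma 4.4 on $[T_m,t_m]$, with $\beta=0$. Thus $D_m(t_m)\to0$, a contradiction. ∎

## 5. Almost monotonicity of the momentum

We assume (4.1) and consider times $t\ge\Theta L$. Lemma 4.2 then gives $|z_k/t-c_k|\le\mu$. Let $\alpha$ be a smooth concave function with $\alpha(r)=r$ for $r\le c_-$ and $\alpha'(r)=0$ for $r\ge c_+$. Write $y=x/t$, $\hat x=x/|x|$ and $\xi_k=(x-z_k)/t$. For $|v_k-c_k|\le\mu$ define
$$X=\alpha(|y|)\hat x+\sum_k\chi(\xi_k)\big(v_k-y+|\xi_k|^\mu\xi_k\big),$$
$$w=\frac1t\Big(\alpha'(|y|)+\sum_k\chi(\xi_k)(|\xi_k|^\mu-1)\Big),\qquad b=\frac1t\Big(\frac{\alpha(|y|)}{|y|}-\alpha'(|y|)\Big).$$
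Both $w$ and $b$ are nonnegative. The first is supported in $|x|\le c_+t$ and the second in $|x|\ge c_-t$. We have
$$DX=M+b(I-\hat x\otimes\hat x),\qquad M=w(I+O(\mu)),\qquad|\partial_tX|\le(c_++C\mu)w.\tag{5.1}$$

Indeed, for $|\xi_k|\le r_0$ we have $X=v_k+|\xi_k|^\mu\xi_k$. There $DX=w(I+\mu\hat\xi_k\otimes\hat\xi_k)$ and $\partial_tX=-DX(\dot z_k+\xi_k)$. For $r_0\le|\xi_k|\le2r_0$, the difference $X-y$ is $O(\mu)$ and its derivatives are $O(\mu/t)$. Elsewhere $M=wI$ and $\partial_tX=-wy$.

For small $\mu$ we also have $|X|\le c_+$. Moreover $X(t,z_k+\cdot)\to v_k$ locally uniformly as $t\to\infty$.

**Proposition 5.1.** *Let $\mu$, and then $\delta_1$, be small enough, and let $L$ be large. For $\Theta L\le T\le T'\le t^*$,*
$$\frac{1-\kappa_0}4\int_T^{T'}\!\!\int w\bar e-\Big[\int X\cdot p\Big]_T^{T'}\lesssim\frac1{\log T}+\ell(T),\qquad\ell(T):=\|e^{T\Delta}(n,\nabla\theta)(T)\|_2^2.$$

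### 5.1. Equipartition

Let $R\ge T/2$ be a power of two. We work on the time interval $J_R=[T,T']\cap[0,2R]$. Double integrals are over $J_R\times\mathbf R^3$, and $\|\cdot\|$ is the norm of $L^\infty(J_R,L^1)$.

A *weight* is a function $W$, supported in $|x|\le2R$, with $|W|\lesssim R^{-1}$ and with $C^\mu$ seminorm in $(t,x)$ bounded by $\lesssim R^{-1-\mu}$. Let $0<\sigma\le1$ and $G=\partial_tY_0+\operatorname{div}Y$. Then
$$\|G\|\lesssim1,\quad\|(Y_0,Y)\|\lesssim\sigma R\quad\Longrightarrow\quad\Big|\iint WG\Big|\lesssim\sigma^\mu.\tag{5.2}$$
To see this, extend $W$ as a constant in time, mollify it at scale $\sigma R$, and integrate by parts. The boundary terms are $\lesssim\sigma$.

We call $G$ *small* if $\|G\|\lesssim(\log R)^{-2}$. We write $G\equiv G'$ if $G-G'$ is a small function plus a function as in (5.2) with $\sigma=R^{-1/8}$. In that case $|\iint W(G-G')|\lesssim(\log R)^{-2}$. For example, $e^{\tau\Delta}G\equiv G$ whenever $\|G\|\lesssim1$ and $\tau\le R^{7/4}$.

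Set
$$A=(\log R)^6,\qquad s_0=A^2,\qquad s_1=R^{3/2},\qquad\tau(s)=A(s+s_0),\qquad\tau_0=\tau(0).$$
For each of the fields $f=n,\theta,p,\pi$ write $f_s=e^{s\Delta}f$. By Lemma 4.3, in every $H^m$ norm,
$$\nabla(n,\nabla\theta)_s,\ (p,\pi)_s\ \text{ are }\lesssim(1+s)^{-1/2},\qquad\nabla(p,\pi)_s\ \text{ is }\lesssim(1+s)^{-1}.\tag{5.3}$$

Let $\Phi$ be a quadratic expression in these fields and their spatial derivatives. Denote by $\Phi_s$ its value on the fields $f_s$, and by $\Phi'_s$ the sum over $i$ of its values on the fields $\partial_if_s$. Define
$$\mathcal S[\Phi]=2\int_0^{s_1}e^{\tau(s)\Delta}\Phi'_s\,ds,\qquad\mathcal K[\Phi]=(A+1)\int_0^{s_1}e^{\tau(s)\Delta}\Phi_s\,ds.$$
The operation $\mathcal S$ spreads each wave over many wavelengths and preserves nonnegative forms. Since $\partial_s\Phi_s=\Delta\Phi_s-2\Phi_s'$,
$$\mathcal S[\Phi]=e^{\tau_0\Delta}\Phi-e^{\tau(s_1)\Delta}\Phi_{s_1}+\Delta\mathcal K[\Phi].\tag{5.4}$$

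Suppose that $\theta$ enters $\Phi$ only through its derivatives. Then $\|\mathcal S[\Phi]\|\lesssim1$, because $2\int_0^\infty\|\nabla f_s\|_2^2\,ds=\|f\|_2^2$. Also $\|\nabla\mathcal K[\Phi]\|\lesssim A^{1/2}R^{3/4}$. Hence
$$\mathcal S[\Phi]\equiv\Phi-\Phi_{s_1}.\tag{5.5}$$

**Lemma 5.2.** *We have $\mathcal S[\mathcal L]=\frac12\partial_t\mathcal S[n\theta]+O(e^{\tau_0\Delta}\mathfrak c)+\text{small}$. Moreover $\nabla\mathcal S[n\theta]$ is small and $\partial_t\mathcal S[n\theta]\equiv0$.*

*Proof.* Every solution of (4.2) satisfies
$$\mathcal L=\tfrac12\partial_t(n\theta)+\operatorname{div}\big(\theta\nabla\theta+\theta p-\tfrac14n\nabla n\big)-\mathcal T.$$
The fields $\partial_if_s$ also solve (4.2), so we may apply $\mathcal S$ to this identity.

Let $\Phi$ be $n\theta$ or the vector under the divergence. By (5.3), $\|\Phi'_s\|\lesssim(1+s)^{-1/2}$. Thus $\|\mathcal S[\Phi]\|\lesssim R^{3/4}$ and
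$$\|\nabla\mathcal S[\Phi]\|\lesssim\int_0^{s_1}\tau(s)^{-1/2}(1+s)^{-1/2}ds\lesssim A^{-1/2}\log R=(\log R)^{-2}.$$
The identity then shows that $\|\partial_t\mathcal S[n\theta]\|\lesssim1$, which proves the last two assertions.

Finally, $\|\mathcal T_s\|\lesssim(1+s)^{-1/2}$, so $\|\Delta\mathcal K[\mathcal T]\|\lesssim s_0^{-1/2}$. By (5.4) and (4.5), $\mathcal S[\mathcal T]=O(e^{\tau_0\Delta}\mathfrak c)+\text{small}$. ∎

It remains to control the longest waves, which (5.5) leaves out.

**Lemma 5.3.** *Let $W_R$ be a weight for each dyadic $R\ge T/2$, with uniform constants. Then*
$$\sum_R\Big|\iint W_R\,\mathcal L_{s_1}\Big|\lesssim T^{-1/2}+\ell(T).$$

*Proof.* The homogeneous version of (4.2) conserves $\int(|\nabla\theta|^2+\frac12n^2+\frac14|\nabla n|^2)$. Consider its solution with data $\mathbf 1_{\{-\Delta\le1\}}(n,\nabla\theta)_{s_1}(T)$. By Duhamel's formula and (5.3), it differs from $(n,\nabla\theta)_{s_1}$ on $J_R$ by $\lesssim R/s_1=R^{-1/2}$ in $H^1\times L^2$. It therefore suffices to treat this free solution.

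Split it into pieces $(n^i,\nabla\theta^i)$ with frequencies in $(2^{i-1}/R,2^i/R]$, where $i\in\mathbf Z$ and $2^i\le R$. Let $a_i$ be their $L^2$ norms at time $T$. For $i\le l$, let $\mathcal L^{il}$ be the polarization of $\mathcal L$ evaluated on the pieces $i$ and $l$.

Bernstein's inequality gives $|\iint W_R\mathcal L^{il}|\lesssim2^{3i/2}a_ia_l$. The free equations give
$$\mathcal L^{il}=\tfrac12\partial_t(n^i\theta^l)+\operatorname{div}\big(\theta^l\nabla\theta^i-\tfrac14n^i\nabla n^l\big).$$
For $l\ge0$, (5.2) with $\sigma=2^{-l}$ then gives the bound $2^{-\mu l}a_ia_l$.

Combining the two bounds, $|\iint W_R\mathcal L^{il}|\lesssim2^{-\mu(|i|+|l|)/2}a_ia_l$ in all cases. The sum over $i$ and $l$ is $\lesssim\sum_i2^{-\mu|i|/2}a_i^2$. As $R$ varies, a fixed frequency annulus receives each index $i$ at most once. Since $s_1\ge T$, the sum over $R$ is $\lesssim\ell(T)$. ∎

### 5.2. The transverse stress

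Let $\chi_R$ be a smooth dyadic partition of unity in $(t,x)$, with $\chi_R$ supported in $R/2\le|(t,x)|\le2R$. Put $b_R=\chi_Rb$. The entries of $b_R(I-\hat x\otimes\hat x)$ are weights, with Lipschitz constants $\lesssim R^{-2}$.

**Lemma 5.4.** *If $\delta_1$ is small and $L$ is large, then*
$$-\iint b_R(\operatorname{tr}S-S\hat x\cdot\hat x)\lesssim(\log R)^{-2}+\Big|\iint b_R\mathcal L_{s_1}\Big|.$$

*Proof.* We modify $(p,S)$ so that Proposition 3.1 applies.

*Step 1: the modified conservation law.* Put $S_0=S_+-(\mathcal L+\frac14\Delta(n^2))I$. A direct computation from (4.2) gives
$$\partial_t(n\nabla\theta)+\operatorname{div}S_0=F:=n\nabla\pi-2(\operatorname{div}p)\nabla\theta.$$
By (5.3), $\|F_s\|\lesssim(1+s)^{-1}$. Hence $g=\mathcal K[F]$ satisfies $\|Dg\|\lesssim A^{1/2}s_0^{-1/2}\log s_0$, so $Dg$ is small. Define
$$\tilde p=e^{\tau_0\Delta}(p-n\nabla\theta)+\mathcal S[n\nabla\theta]-\tfrac12\nabla\mathcal S[n\theta],$$
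$$\tilde S=e^{\tau_0\Delta}(S-S_0)+\mathcal S[S_0]+\tfrac12\partial_t\mathcal S[n\theta]\,I-\big(Dg+Dg^T-(\operatorname{div}g)I\big).$$
The last bracket is symmetric and has divergence $\Delta g$. By (4.3) and (5.4),
$$\partial_t\tilde p+\operatorname{div}\tilde S=\tilde f:=-e^{\tau(s_1)\Delta}F_{s_1},\qquad\|\tilde f\|\lesssim R^{-3/2},\qquad\|(\tilde p,\tilde S)\|\lesssim1.$$
By (5.5) and Lemma 5.2,
$$S\equiv\tilde S+(S_+)_{s_1}-\mathcal L_{s_1}I.\tag{5.6}$$

The functions $e^{\tau_0\Delta}\operatorname{div}Z$, $e^{\tau_0\Delta}\Delta(n^2)$ and $\Delta\mathcal S[n^2]$ are small. So (4.4) and Lemma 5.2 give
$$\tilde S\ge\tilde S_+-\nu I,\qquad\tilde S_+:=2e^{\tau_0\Delta}Q+\mathcal S[S_+]\ge0,\qquad0\le\nu=Ce^{\tau_0\Delta}\mathfrak c+\text{small}.\tag{5.7}$$

*Step 2: $\nu$ is a small fraction of the trace.* Let $\Omega$ be the open $2R^{1/2}$-neighbourhood of the support of $b_R$, intersected with the interior of $J_R\times\mathbf R^3$. Since $|z_k|\le(c_--r_0)t$, the set $\Omega$ lies at distance $\gtrsim R$ from the cores. Put $\omega_0=\omega\mathbf 1_{\mathcal C^c}\le C\delta_1$. On $\Omega$ we then have
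$$\nu\le Ce^{\tau_0\Delta}(\omega_0K)+\text{small}.\tag{5.8}$$

Let $u=(\nabla\theta,\nabla n)$. By Lemma 4.3, $\omega_0K\le C\delta_1\operatorname{tr}Q+C\omega_0|u|^2$. Comparing $u$ with its Gaussian mean gives
$$e^{s_0\Delta}(\omega_0|u|^2)\le C\delta_1\big(e^{s_0\Delta}|u|^2-|u_{s_0}|^2\big)+2|u_{s_0}|^2e^{s_0\Delta}\omega_0.$$
The last term is small, since its $L^1$ norm is at most $2\|u_{s_0}\|_\infty\|u\|_2\|\omega\|_2\lesssim s_0^{-3/4}$.

The bracket equals $2\int_0^{s_0}e^{(s_0-s)\Delta}|\nabla u_s|^2ds$. Apply $e^{(\tau_0-s_0)\Delta}$. For $s\le s_0$, the heat kernel at time $\tau_0-s$ is at most $8$ times the kernel at time $\tau(s)$. So the bracket is turned into at most $8\mathcal S[|u|^2]$.

We conclude that $\nu\le C\delta_1\operatorname{tr}\tilde S_++\text{small}$ on $\Omega$. By (5.7), $\operatorname{tr}\tilde S_+\le\operatorname{tr}\tilde S+3\nu$. Choose $\delta_1$ so that $C\delta_1\le\varepsilon_0/(1+3\varepsilon_0)$. Then
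$$\nu\le\varepsilon_0\operatorname{tr}\tilde S+\text{small}\qquad\text{on }\Omega.$$

*Step 3: $\nu$ lives on a thin set.* We have $\partial_t\psi\in L^\infty H^{-1}$ and $\nabla\psi\in L^\infty L^2$. For $|t-t'|\le1$, interpolation gives
$$\|\psi(t)-\psi(t')\|_2\lesssim|t-t'|^{1/2},\qquad\|\psi(t)-\psi(t')\|_4\lesssim|t-t'|^{1/8}.$$
Hence $|\omega(t,x)-\omega(t',x)|\lesssim|t-t'|^{1/8}$.

Let $\vartheta=(\log R)^{-2}$. At any fixed time, the set $\{\omega\ge\vartheta/2\}$ is covered by $\lesssim\vartheta^{-2}$ unit balls, because $\omega^2\le Ce^\sharp$. Sample the times with a step comparable to $\vartheta^8$. Over a unit time interval, $\{\omega\ge\vartheta\}$ is then covered by $\lesssim\vartheta^{-10}$ unit balls.

Let $\mathcal B$ be the spatial $\tau_0$-neighbourhood of $\{\omega\ge\vartheta\}$. It is $h$-thin with $h=(\log R)^{21}$. In (5.8), the contribution of $\{\omega<\vartheta\}$ is small. The contribution of $\{\omega\ge\vartheta\}$ is small outside $\mathcal B$, by Gaussian decay. Thus (3.1) holds for $\tilde S$, with $\|r\|_{L^1(\Omega)}\lesssim R(\log R)^{-2}$.

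*Step 4: conclusion.* Let $m$ be the largest integer with $h_m\le R^{1/2}$. Then $7^m\gtrsim\log R/\log\log R$. Proposition 3.1 bounds the integral of $\mathcal N(\varphi*\tilde S)$ by $\lesssim R(\log R)^{-2}$.

In the integral against $b_R(I-\hat x\otimes\hat x)$, we may discard the times within $R^{1/2}$ of the ends of $J_R$ and replace $\tilde S$ by $\varphi*\tilde S$. The cost is $\lesssim R^{-1/2}$. Hence
$$-\iint b_R(\operatorname{tr}\tilde S-\tilde S\hat x\cdot\hat x)\lesssim(\log R)^{-2}.$$
The lemma follows from (5.6), since $(S_+)_{s_1}\ge0$. ∎

### 5.3. Proof of Proposition 5.1

By (4.3),
$$\frac d{dt}\int X\cdot p=\int(\partial_tX\cdot p+DX:S).$$
The definitions give $\bar e+\mathcal L\le\operatorname{tr}(S_++2Q)\le2\bar e$. By (5.1), (4.4) and (4.6), the integrand is therefore at least
$$(1-\kappa_0-C\mu)w\bar e-Cw\mathfrak c+(w-\operatorname{tr}M)\mathcal L+\operatorname{tr}M\operatorname{div}Z+b(\operatorname{tr}S-S\hat x\cdot\hat x).$$
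Fix $\mu$ so that $C\mu\le(1-\kappa_0)/2$.

Split the last three terms with the partition $\chi_R$. The functions $\chi_R\operatorname{tr}M$ and $W_R=\chi_R(w-\operatorname{tr}M)$ are weights, as is $|W_R|$, and $|W_R|\le C\chi_Rw$. We have $\operatorname{div}Z\equiv0$. By (5.5) and Lemma 5.2,
$$\Big|\iint W_R\mathcal L\Big|-C\iint\chi_Rw\mathfrak c\lesssim(\log R)^{-2}+\Big|\iint W_R\mathcal L_{s_1}\Big|.$$
The term containing $b$ is controlled by Lemma 5.4. Now sum over $R$, using Lemma 5.3 and $\sum_{R\ge T/2}(\log R)^{-2}\lesssim1/\log T$:
$$\int_T^{T'}\!\!\int w\Big(\frac{1-\kappa_0}2\bar e-C\mathfrak c\Big)-\Big[\int X\cdot p\Big]_T^{T'}\lesssim\frac1{\log T}+\ell(T).$$

Finally, $w$ varies by $\lesssim t^{-1-\mu}$ over bounded distances and vanishes at the $z_k$. Since $\omega K\le C\delta_1\bar e$ outside $\mathcal C$,
$$\int w\mathfrak c-C\delta_1\int w\bar e\lesssim t^{-1-\mu}.$$
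For small $\delta_1$ the cubic term is absorbed, with a remainder $\lesssim T^{-\mu}$. ∎

## 6. Extensions and some further problems

### 6.1. Decay of the energy between the waves

The positive term in Proposition 5.1 was not needed for stability. It gives our second result.

**Proposition 6.1.** *Let $\psi$ be as in Proposition 4.1, with $\delta_0$ small and $L_0$ large. There are smooth curves $z_k(t)$, at bounded distance from the points $x_k(t)$ constructed there, such that*
$$\int_1^\infty\int_{|x|\le(\sqrt2-\varepsilon)t}\Big(\min_k\frac{|x-z_k(t)|}t\Big)^{\varepsilon}\Big(|\nabla\psi|^2+\tfrac12(1-|\psi|^2)^2\Big)\,dx\,\frac{dt}t<\infty.$$

*Proof.* Section 4.3 shows that (4.1) holds for all times, and we take the curves of Lemma 4.2. Since $\int X\cdot p$ is bounded, Proposition 5.1 gives $\int_{\Theta L}^\infty\int w\bar e<\infty$.

We have $e^\flat=K+\frac12n^2+\frac12\operatorname{Var}\eta$. By (4.7), $\operatorname{Var}\eta\le C\,\mathbf 1_{B(0,2)}*K$, and by Lemma 4.3, $K\le C(\bar e+\mathbf 1_{\mathcal C})$. As at the end of Section 5, it follows that
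$$\int we\lesssim\int w\bar e+t^{-1-\mu}.$$
On $|x|\le c_-t$ we have $tw\gtrsim\min_k|\xi_k|^\varepsilon$, because $\mu\le\varepsilon$. Since $c_->\sqrt2-\varepsilon$, the result follows. ∎

### 6.2. Open problems

Proposition 4.1 keeps each wave close to the translates of its family $\mathcal G_k$. It keeps it close to the translates of one profile whenever that profile is a strict local minimizer modulo translations. Lemma 2.2 leaves out the threshold momentum $q_0$ and the at most countably many corners of $E_{\min}$. At those momenta the result applies to the families that satisfy Definition 2.1.

Equal velocities and colliding trajectories are not covered, and the interaction between the waves is expected to matter in those cases. Proposition 6.1 gives no information at bounded distance from the waves. It remains to decide whether each of them converges there to an exact travelling wave.
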